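\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}

\begin{document}

\title[A Strongly Aperiodic Translational Monotile]{A Strongly Aperiodic Translational Monotile and the Undecidability of Periodic Tiling with One Tile}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Greenfeld and Tao disproved the periodic tiling conjecture in high dimensions. In 2026, OpenAI found a counterexample in dimension $3$, and Demaine and Langerman showed that translational tiling with one polycube is undecidable. The tilings in all these constructions still repeat in all but two directions. We construct a connected polycube that tiles $\R^3$ by translations, although none of its tilings has a nonzero period, or is even a finite union of sets with nonzero periods. We also show that it is undecidable whether one polycube admits a periodic translational tiling. For tiles made of unit cubes, dimension $3$ is optimal in both results.
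\end{abstract}

\maketitle

\section{Introduction}

Wang \cite{wang61} asked whether one can decide if a finite set of unit squares with colored edges tiles the plane with matching colors. Berger showed that one cannot, and that some sets tile only aperiodically. Gurevich and Koryakov then proved that periodic tilings are just as hard to detect.

\begin{theorem}[\cite{b66,gk72}]\label{thm_classical}
No algorithm separates the sets of Wang tiles that tile the plane periodically from those that do not tile it at all.
\end{theorem}

Much later work asks how few tiles suffice for such behavior when only translations are allowed. In the plane, tilability is undecidable for $11$ polyominoes by Ollinger \cite{o09} and for $5$ by Kim \cite{k25a}. If tiles may be disconnected, it is undecidable for $4$ by Yang and Zhang \cite{yz25} and for $3$ by \cite{mit25}. A single tile of $\Z^2$ always admits a periodic tiling \cite{b20}. Greenfeld and Tao showed that this fails in high dimensions \cite{gt24}, and obtained undecidability for one tile when the dimension is part of the input \cite{gt25}. Recently OpenAI \cite{oai26} constructed an aperiodic tile in $\Z^3$, and Demaine and Langerman \cite{dl26} proved that tiling with one polycube is undecidable.

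These monotiles are built in a group $\Z^2\times G_0$ with $G_0$ finite and then lifted to $\Z^d$, as in \cite{mss22}. They therefore have tilings with $d-2$ independent periods. A three-dimensional monotile whose tilings have no period was announced in \cite{t26}, but it needs rotations.

We identify a translational tiling with its set of translation vectors. It is \textit{periodic} if it is invariant under a lattice of full rank. It is \textit{weakly periodic} if it is a finite union of sets, each invariant under some nonzero vector. Every tiling of $\Z^2$ by one tile is weakly periodic \cite{gt21}, and the results above leave the following problem open.

\begin{problem}[Periodicity with One Tile]\label{pro_main}
Does every translational tile of $\Z^3$ admit a tiling with a nonzero period, or at least a weakly periodic tiling? Can one decide whether it admits a periodic tiling?
\end{problem}

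Our main result answers these questions in the negative.

\begin{theorem}\label{thm_main}
From a Turing machine $\mathcal M$ one can compute a face-connected polycube $Q$ whose translational tilings of $\R^3$ behave as follows.
\begin{enumerate}
\item If $\mathcal M$ accepts the empty input, then $Q$ has a periodic tiling.
\item If $\mathcal M$ rejects it, then $Q$ has no tiling.
\item If $\mathcal M$ runs forever, then $Q$ has a tiling, but no weakly periodic tiling.
\end{enumerate}
\end{theorem}

\begin{corollary}
Some connected polycube tiles $\R^3$ by translations, but has no weakly periodic tiling. In particular, none of its tilings has a nonzero period.
\end{corollary}

The symmetry group of each such tiling is finite, so this tile is \textit{strongly aperiodic}. Since no algorithm separates accepting machines from rejecting ones, we also obtain Theorem \ref{thm_classical} for one tile.

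\begin{corollary}
No algorithm separates the polycubes that have a periodic translational tiling from those that have no translational tiling. In particular, periodic tilability is undecidable, and the least covolume of a period lattice has no computable upper bound.
\end{corollary}

As in Ollinger's framework \cite{o09,yz25}, our tilings consist of a rigid background and some movable parts. The movable parts slide along three families of lines, one parallel to each axis, and each family spells a solution of a $p$-adic Sudoku puzzle. The puzzle is a truncated variant of the two-prime Sudoku of \cite{gt25}, which builds on ideas of Aanderaa and Lewis. Testing an invariance by displacing part of a tile comes from \cite{gt24,oai26}. A nonuniform multiset with uniform line sums, together with blocks of coprime sizes, is used in \cite{oai26} to exclude trivial solutions.

The new ingredient is a way to force a rigid finite structure with one distinguished point, which all three families of lines must share. This point stays at rest only where three aperiodic sequences allow it, and that destroys weak periodicity.

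Section \ref{sec_bb} collects the building blocks. Section \ref{sec_tiles} defines the tiles, and Section \ref{sec_proof} proves Theorem \ref{thm_main}. Section \ref{sec_remark} lists some open questions.

\section{Building Blocks}\label{sec_bb}

A set $A\subseteq\Z^3$ is a \textit{co-tile} of a finite set $F$ if $1_A*1_F=1$. We write $\Z_p$ for the $p$-adic integers and $v_p$ for the $p$-adic valuation. Throughout,
\[(p_1,p_2,p_3)=(5,7,11),\qquad (r_1,r_2,r_3)=(13,17,19),\qquad P=p_1p_2p_3 .\]

\subsection*{Framed tilings}
Consider Wang tiles with a distinguished \textit{frame color}. For $k,k'\in\{1,2,\dots,\infty\}$, a \textit{framed tiling} of size $k\times k'$ is a Wang tiling of $[0,k)\times[0,k')$ in which exactly the boundary edges have the frame color.

\begin{lemma}\label{lem_frame}
From $\mathcal M$ one can compute a set of Wang tiles with the following properties. If $\mathcal M$ accepts, there is a framed tiling with $k=k'<\infty$. If $\mathcal M$ rejects, there is no framed tiling. If $\mathcal M$ runs forever, framed tilings exist, and all have $k=k'=\infty$.
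\end{lemma}

\begin{proof}
This is the classical simulation with a fixed origin \cite{bu62}. We may assume that $\mathcal M$ works on a one-way tape, idles after accepting, and visits infinitely many cells if it neither accepts nor rejects. Use the usual tiles, in which successive rows of horizontal edges are successive configurations, with no tile for the rejecting state. The tiles along the south frame write the initial configuration, with the head in the corner. The head cannot cross the frame, and it may occur in a tile along the north frame only in the accepting state.
\end{proof}

We fix this set of Wang tiles.

\subsection*{The puzzle}
Let $p,p'$ be two of the $p_i$, let $r$ be one of the $r_j$, and put $I=\{0,\dots,Pr\}$. A \textit{$p$-digit} is an element of $(\Z/p^2)^\times\cup\{0\}$. Its \textit{sign} is $+$ if it is a square modulo $p$, and $-$ otherwise.

Let $f\colon\Z\to\Z/p^2$ be affine and not identically zero modulo $p$. A position $c$ has \textit{depth} $0$, $1$ or $2$ according as $f(c)$ is a unit, a nonzero multiple of $p$, or zero. A sequence $(d_c)_{c\in I}$ of $p$-digits is \textit{regular} if it is identically zero, or if for some such $f$:
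\begin{itemize}
\item $d_c=f(c)$ at all positions of depth $0$;
\item either $d_c\equiv f(c)/p\pmod p$ at all positions of depth $1$, or $d_c=0$ at all of them.
\end{itemize}
Two choices of $f$ agree outside two classes modulo $p$. Hence a nonzero regular sequence determines $f$ and the depths.

A \textit{symbol} consists of a residue $\rho\in\Z/pp'$, a $p$-digit $d$, a $p'$-digit $d'$, and a Wang tile, which is replaced by a blank exactly when $d=0$ or $d'=0$. We require $d\equiv\rho\pmod p$ if $p\nmid\rho$, and $d'\equiv\rho\pmod{p'}$ if $p'\nmid\rho$. The west edge of the Wang tile must have the frame color exactly when $p\nmid\rho$, and the south edge exactly when $p'\nmid\rho$.

A \textit{Sudoku word} is a sequence of symbols indexed by $I$ in which $\rho$ is affine and both digit sequences are regular. If neither digit sequence is zero, each position has a pair of depths, and we impose three more rules.
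\begin{itemize}
\item All positions of depth $(0,0)$ carry the same Wang tile $\mathsf t$.
\item A position of depth $(1,0)$ is blank if the east edge of $\mathsf t$ has the frame color. Otherwise it carries a Wang tile that fits to the east of $\mathsf t$.
\item The same holds for depth $(0,1)$ and the north edge.
\end{itemize}
An \textit{idle word} is a triple $(\gamma,\varepsilon,\varepsilon')$ with $0\ne\gamma\in\Z/r$ and $\varepsilon,\varepsilon'\in\{+,-\}$. Let $\Omega$ be the finite set of all words of both kinds. The idle word $(1,+,-)$ is the \textit{hub}.

The puzzle is played on $\Pi=\{(z,z')\in\Z^2: z\equiv z'\bmod P\}$. Its \textit{letters} are the following functions on $\Omega$, each with an associated vector of $\Pi$.
\begin{itemize}
\item The sign $\varepsilon$, with vector $(0,P)$. On a Sudoku word it is the sign of $d_0$.
\item The sign $\varepsilon'$, with vector $(P,0)$. On a Sudoku word it is the sign of $d'_{Pr}$.
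\item For each $c\in I$, the symbol at position $c$, with vector $(-c,Pr-c)$. On idle words it has the value ``none''.
\end{itemize}
There are also three \textit{clocks} $\ell\in\{p,p',r\}$. Their \textit{times} are the functions $\varphi_p=z$, $\varphi_{p'}=z'$ and $\varphi_r=z-z'$, taken modulo $\ell$. Their \textit{readings} $\gamma_\ell\in\Z/\ell$ are partial functions on $\Omega$. A Sudoku word has $\gamma_p=\rho_0\bmod p$, $\gamma_{p'}=\rho_0\bmod p'$ and $\gamma_r=0$. An idle word has only the reading $\gamma_r=\gamma$.

A \textit{solution} is a map $w\colon\Pi\to\Omega$ with two properties. Each letter of $w$ is invariant under its vector. For each clock there is a map $\eta$ such that $\eta(\gamma_\ell(w))=\varphi_\ell$ wherever the reading is defined. The solution is \textit{exact} if each $\eta$ is the identity.

A \textit{$p$-adic sign sequence} with \textit{center} $\theta\in\Z_p$ is a function on $\Z$ whose value at each $z\neq\theta$ is, up to one global sign, the Legendre symbol of the unit part of $z-\theta$.

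\begin{lemma}\label{lem_puzzle}
\textup{(a)} Suppose there is a framed tiling of size $k\times k$. Put $s_p(m)=m/p^{v_p(m)}\bmod p^2$ if $v_p(m)<k$, and $s_p(m)=0$ otherwise. Then there is an exact solution in which $\varepsilon$ and $\varepsilon'$ are the signs of $s_p(z)$ and $s_{p'}(z')$. It is periodic if $k<\infty$.

\textup{(b)} Every solution yields a framed tiling. If this tiling has size $\infty\times\infty$, then $\varepsilon$ is a $p$-adic sign sequence in $z$, and $\varepsilon'$ is a $p'$-adic sign sequence in $z'$.
\end{lemma}

\begin{proof}
Let $\Pi_0=\{(a,a+Prb):a,b\in\Z\}$.

(a) Give $m\in\Z$ the symbol consisting of $m\bmod pp'$, $s_p(m)$, $s_{p'}(m)$, and the Wang tile at $(v_p(m),v_{p'}(m))$ if there is one. At $(a,a+Prb)$ put the symbols of the integers $a+cb$, $c\in I$. With $e=\min(v_p(a),v_p(b))$, the $p$-digits vanish if $e\ge k$, and otherwise they are regular with $f(c)=(a+cb)/p^e$. The same holds for $p'$, and the rules for Wang tiles follow. Outside $\Pi_0$ put the idle word with the required reading and signs.

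(b) For the clock $r$, the map $\eta$ is onto and hence bijective. So the Sudoku words occupy one coset of $\Pi_0$, which we translate to $\Pi_0$. The symbol at position $c$ of $w(a,a+Prb)$ depends only on $c$ and $m=a+cb$. We thus have an array of symbols on $I\times\Z$ in which every \textit{line} $m=a+cb$ is a Sudoku word. We use the following fact.

\smallskip
$(*)$ \textit{A function $\{(c,m):p\nmid m\}\to\Z/p$ that is affine along every line is affine.}
\smallskip

Indeed, lines of slopes $0$ and $1$ show that it depends only on $(c,m)$ modulo $p$. Subtract an affine function so that it vanishes at $(0,2)$ and on the row $m=1$. It then vanishes on all lines of nonzero slope through $(0,2)$, that is, whenever $c\ne0$ and $m\ne0,2$. Every line of slope $1$ has at least $p-3\ge2$ such points, which proves $(*)$.

By $(*)$ and lines of slope $1$, the residue $\rho$ is affine modulo $p$ on the whole array. By the clock $p$, it is not constant in column $0$. So after a shear $m\mapsto m+\alpha c+\beta$ and multiplication of the digits by a unit, the array $d$ of $p$-digits satisfies
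\begin{equation}\label{eq_hyp}
d\text{ is regular on every line, and } d(c,m)\equiv m \pmod p\text{ if }p\nmid m.
\end{equation}

Consider a line containing a cell with $p\nmid m$. Its function $f$ agrees with $m$ modulo $p$ outside two classes, and hence everywhere. So $d=f$ at its cells with $p\nmid m$. Applying $(*)$ to $(d-m)/p$ gives $d=(1+p\lambda)(m+p(\alpha c+\beta))$ on all such cells, for some integers $\lambda,\alpha,\beta$. After dividing by $1+p\lambda$ and shearing by a multiple of $p$, we have $d\equiv m\pmod{p^2}$ for $p\nmid m$. Then $f\equiv m \pmod{p^2}$ on all these lines.

We claim that $d_1(c,m)=d(c,pm)$ either satisfies \eqref{eq_hyp} or vanishes identically. It is regular on every line. For $p\nmid m$, a line of slope $1$ through $(c,pm)$ shows that $d_1(c,m)$ is $0$ or is congruent to $m$ modulo $p$. Suppose it is $0$ for some such $(c,m)$. Then row $m$ of $d_1$ vanishes, since otherwise its function $f$ would be congruent to $m$ everywhere. If $m'\not\equiv0,m\pmod p$, the cells $(c,pm')$ and $(c\pm p,pm)$ have depth $1$ on a common line, so row $m'$ vanishes too. Repeating this from $m'$, all rows prime to $p$ vanish. By regularity, $d_1$ then vanishes on every line of slope $1$. This proves the claim.

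Now iterate. The shear made at step $e\ge0$ is divisible by $p^{e+1}$ in the original coordinates, so it does not disturb the earlier steps. We obtain $k\in\{1,\dots,\infty\}$ and $\mu=m-\alpha c-\beta$, with $\alpha,\beta\in\Z_p$, such that the original array satisfies
\begin{equation}\label{eq_digits}
d(c,m)=\lambda_e\,\mu/p^e\quad\text{if } v_p(\mu)=e<k .
\end{equation}
Here the units $\lambda_e$ are congruent modulo $p$. Moreover $p\nmid\rho$ exactly when $v_p(\mu)=0$, and if $k$ is finite then $d=0$ wherever $v_p(\mu)\ge k$. The prime $p'$ gives $k'$ and $\mu'$ in the same way.

Every finite pair $(v_p(\mu),v_{p'}(\mu'))$ occurs in every column. Take a cell with pair $(e,e')$, where $e<k$ and $e'<k'$, and a cell in an adjacent column with pair $(e,e')$, $(e+1,e')$ or $(e,e'+1)$. On the line through them we have $f=\lambda_e\mu/p^e$, and likewise for $p'$. So the first cell has depth $(0,0)$, and the second has depth $(0,0)$, $(1,0)$ or $(0,1)$, respectively. Hence the Wang tile depends only on $(e,e')$, and these tiles form a framed tiling of size $k\times k'$. The last assertion is \eqref{eq_digits} in column $0$, and its analogue for $p'$ in column $Pr$.
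\end{proof}

\subsection*{Merging tiles}
The next lemma combines the stacking idea of \cite{gt24} with connecting corridors as in \cite{gk23,k25b}. It introduces no finite factor, and hence no period.

\begin{lemma}\label{lem_merge}
From nonempty finite sets $F_1,\dots,F_s\subset\Z^3$ one can compute an integer $B\geq 1$ and a connected polycube $Q$ whose tilings of $\R^3$ are exactly the sets $x+BA$, where $x\in\R^3$ and $A$ is a common co-tile of the $F_i$.
\end{lemma}

\begin{proof}
In the cube $\{0,\dots,4\}^3$, move the central cell of each face $x_j=0$ by $5e_j$, and call the result $O$. Each dent has five neighbors in $O$. So the only translate of $O$ that is disjoint from $O$ and covers the $j$-th dent is $O-5e_j$.

Let $b$ be large, $B=5b$, and $O_b=bO+\{0,\dots,b-1\}^3$. This is a complete residue system modulo $B$. All implied constants below are computable from the $F_i$.

For each $i$ choose a lattice path $\Gamma_i$ that enters $O_b+Bv$ for every $v\in F_1-F_i$. Build it from a bounded number of segments shorter than $b$, whose directions cycle through the three axes. Each segment introduces one new coordinate value. Keep all these values, and the coordinates of the starting points, at distance at least $5$ modulo $b$ from each other and from $0$. Modulo $B$, the paths are then simple and well separated, and they cross the surface of $O_b$ at right angles. Deleting their residues from $O_b$ therefore leaves a connected set $O'$. Put
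\[Q=(O'+BF_1)\cup\bigcup_i(\Gamma_i+BF_i).\]
Every copy of a path touches every copy of $O'$, so $Q$ is connected. Looking at one residue modulo $B$ at a time, $BA$ is a co-tile of $Q$ exactly when $A$ is a common co-tile of the $F_i$.

Let $A'$ be any co-tile of $Q$, and consider the multiset $Z=A'+BF_1$. The set $Q$ has diameter $\lesssim b$ and at least $b^3$ cells, and it differs from $O_b+BF_1$ in $\lesssim b$ cells. So in any ball of radius $100b$, the sets $z+O_b$ with $z\in Z$ cover all but $\lesssim b$ cells exactly once.

Suppose $0\in Z$. For all but $\lesssim b$ points $y\in\{0,\dots,b-1\}^3$, no exceptional cell near $0$ lies in $y+b\Z^3$. On this grid the copies of $O_b$ appear as copies of $O$. So some $z\in Z$ satisfies $y-(z+Be_j)\in\{0,\dots,b-1\}^3$. This $z$ does not depend on $y$, since two candidates would overlap in at least $b^3$ cells. If $z+Be_j\ne0$, the condition fails for at least $b^2$ points $y$. Hence $z=-Be_j$.

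Thus $Z$ is closed under subtracting each $Be_j$, and each element of $Z$ generates copies covering a negative octant. Two classes modulo $B$ would cover an octant twice. So $A'$ lies in one class modulo $B$.

Finally, let $A'$ be a tiling of $\R^3$. For almost every $y$, sampling on $y+\Z^3$ shows that $\lceil A'-y\rceil$ is a co-tile of $Q$. So $\lceil a-y\rceil\equiv\lceil a'-y\rceil\pmod B$ for all $a,a'\in A'$ and almost all $y$. This forces $a-a'\in B\Z^3$.
\end{proof}

\subsection*{Two counting lemmas}
The first rests on a standard fact about tiling large boxes; compare \cite{ks71}.

\begin{lemma}\label{lem_kappa}
Let $K,K'$ be coprime positive integers and let $s\ge1$. For all $q_1,\dots,q_s$ above a computable bound, there is a function $\kappa$ on $\prod_i\Z/q_i$ whose values are nonnegative integer combinations of $K$ and $K'$, and whose sum along every line in direction $i$ is $q_i$.
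\end{lemma}

\begin{proof}
Given $s+1$ distinct primes, every large $s$-dimensional box can be tiled by cubes with these side lengths. Indeed, by induction its base can be tiled using any $s$ of the primes, which gives a slab whose height is their product. These $s+1$ heights have greatest common divisor $1$, so every large height can be reached.

Apply this with primes greater than $KK'$. In a cube of side $a$, let $\kappa=a$ where the coordinate sum is divisible by $a$, and $\kappa=0$ elsewhere.
\end{proof}

A \textit{transversal} of a subgroup is a set that meets each coset exactly once.

\begin{lemma}\label{lem_trans}
For $\sigma$ in a nonempty finite set, let $V_\sigma$ and $S_\sigma$ be abelian groups of the same order $a_\sigma\ge2$. In $G=\bigoplus_\sigma(V_\sigma\oplus S_\sigma)$ put
\[H_0=\bigoplus_\sigma S_\sigma,\qquad H_\sigma=V_\sigma\oplus\bigoplus_{\tau\ne\sigma}S_\tau .\]
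\textup{(a)} For $\xi\in S_\sigma\setminus\{0\}$ and $d\in H_\sigma\setminus H_0$, some common transversal of $H_0$ and all the $H_\tau$ contains $0$ and $\xi+d$.

\noindent\textup{(b)} Some common transversal of all the $H_\tau$ is not a transversal of $H_0$.
\end{lemma}

\begin{proof}
Take a multiset in $\bigoplus_\tau V_\tau$ with $a_\tau$ elements in every coset of every $V_\tau$. Give its elements $S_\tau$-coordinates by numbering the elements in each such coset with $S_\tau$. The result is a transversal of every $H_\tau$. It is a transversal of $H_0$ exactly when all multiplicities are $1$.

For (a), use multiplicity $1$. The two prescribed points lie over different cosets of $V_\tau$ for $\tau\ne\sigma$, and their $S_\sigma$-coordinates differ. So the numberings can be chosen to include both. For (b), use the multiplicity $1+\prod_\tau(1_{\{0\}}-1_{\{v_\tau\}})$, where $0\ne v_\tau\in V_\tau$ and the factor $\tau$ is a function of the $V_\tau$-coordinate.
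\end{proof}

\section{The Set of Test Tiles}\label{sec_tiles}

By Lemma \ref{lem_merge}, it suffices to construct a finite family of tiles whose common co-tiles behave as in Theorem \ref{thm_main}. We first describe the intended co-tile, and then list the tiles. Directions are numbered modulo $3$.

\subsection*{Molecules}
Let $\Omega_j$ be the set of words of the puzzle with $(p,p',r)=(p_{j+1},p_{j+2},r_j)$. \textit{Arm} $j$ consists of $\Omega_j$ and one extra point $o_j$. Identify the three hubs to one point $*$, and let $T$ be the union of the three otherwise disjoint arms. Fix an injection $\iota\colon T\to\{0,\dots,|T|-1\}^3$ that sends $*$ to $0$ and arm $j$ into the $j$-th axis.

A \textit{letter class} of $\Omega_j$ is a nonempty level set of a letter that does not contain $*$. A \textit{clock class} is a nonempty level set of a reading. The one clock class of $\Omega_j$ that contains $*$ is enlarged by the other two arms.

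The \textit{real molecule} is a finite set $X\supset T$. The set $X\setminus\{*\}$ is partitioned into the following \textit{atoms}:
\begin{itemize}
\item for each $u\in T\setminus\{*\}$, an atom $B_u\ni u$ and a partner atom $B'_u$;
\item four \textit{reservoirs} $D_1,\dots,D_4$;
\item the \textit{bulk}.
\end{itemize}
Let $Y$ be $X$ without the bulk, let $Y_0$ be $Y$ without the reservoirs, and let $Y_j=Y_0\cup D_j$ for $j=1,2,3$.

For a letter class or clock class $E$, let $U(E)$ be the union of $E$ and of all $B_u$ and $B'_u$ with $u\in E\setminus\{*\}$, except that one partner is omitted if $*\notin E$. Let $\mathcal U$ consist of $Y$, the atoms inside $Y$, and the sets $U(E)$. The \textit{inert molecule} is another finite set $X'$. Put $K=|X|$ and $K'=|X'|$.

We use the following partitions of $X\sqcup X'$. Their one-point parts are called \textit{singles}, and their other parts are called \textit{blocks}.
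\begin{itemize}
\item The \textit{static partitions} are $\{X,X'\}$ and $\{U,X\setminus U,X'\}$ for $U\in\mathcal U$.
\item The \textit{marker partition} of arm $j$ has the one block $Y_j\setminus\{o_j\}$.
\item Each letter class of $\Omega_j$, and each clock of $\Omega_j$, has its own \textit{index partition}. It has one block, which lies between $Y$ and $X$.
\end{itemize}
Each partition is given a direction. For $U\in\mathcal U$, choose a direction $j$ such that the other two arms lie together in $U$ or together in $X\setminus U$. This is possible by the definition of the classes. The marker partition of arm $j$ has direction $j$. The remaining directions are arbitrary.

\begin{lemma}\label{lem_sizes}
The sizes can be chosen effectively so that the following hold.
\begin{enumerate}
\item The sizes of the blocks (counting $X'$ once) are pairwise coprime and coprime to $Pr_1r_2r_3$. Also $K'>K>2|Y|$.
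\item Each block size is a product of three pairwise coprime factors greater than $|T|$. For index blocks the factors exceed $20|Y_0|$.
\item Different unions of atoms inside $Y$, with or without $*$, have different sizes. Also $|D_j|\ge19|Y_0|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Number the atoms inside $Y$ from $1$ to $s$, with the reservoirs last. Give atom $i$ the size $100^iN\pm1$, with the plus sign exactly for $D_1$, $D_2$ and the $B_u$. Here $N$ is a multiple of $(4\cdot100^s)!$. This gives (3).

The members of $\mathcal U$ and the marker blocks have sizes $\alpha N\pm1$ with distinct $\alpha\in(0,2\cdot100^s)$. A common divisor of two of them divides $\alpha+\alpha'$ or $\alpha-\alpha'$, hence divides $N$, hence is $1$. By the Chinese remainder theorem we can choose $N$ so that each size has three distinct large prime factors. For each index block take a product of three new large primes.

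Now choose $K$, which fixes the bulk. Take $K\equiv0\pmod 6$, and $K\equiv2$ modulo the other primes dividing $N$. Any further prime that divides a block size chosen so far, or a difference of two numbers $|U|$, exceeds $|\mathcal U|+1$. Modulo such a prime, let $K$ avoid $0$ and all the $|U|$. Every remaining prime divides at most one of the numbers $K$ and $K-|U|$. Make each of these numbers divisible by three new large primes, and take $K$ large. Finally, let $K'>K$ be a product of three new large primes.
\end{proof}

\subsection*{Coordinates}
Choose a new prime $q_\pi$ for each partition $\pi$, so large that Lemma \ref{lem_kappa} gives a function $\kappa$ on $\prod_\pi\Z/q_\pi$. Let $M$ be the product of all the $q_\pi$ and all block sizes, and put $n=MPr_1r_2r_3$. By the Chinese remainder theorem, a point $x\in(\Z/n)^3$ is a list of independent residues of $x_1,x_2,x_3$. We name some of them.
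\begin{itemize}
\item A partition $\pi$ of direction $j$ has the \textit{color} $x_j\bmod q_\pi$ and the \textit{row} $x_{j+1}\bmod q_\pi$. We write $t_X$, $t_U$ and $t_j$ for the colors of the static partitions and the marker partitions.
\item A block $\sigma$ of size $a_1a_2a_3$ has the \textit{label} $(x_i\bmod a_i)_{i=1,2,3}$ and the \textit{phase} $(x_{i+1}\bmod a_i)_{i=1,2,3}$.
\item A clock $\ell$ of $\Omega_j$ has the \textit{hand} $y(x)=x_j\bmod\ell$. Its \textit{time} is $\varphi(x)=\varphi_\ell(x_{j+1},x_{j+2})$.
\end{itemize}
The colors, the components of the labels, and the hands are the \textit{attributes} of $x$. All the other residues together form the \textit{site} of $x$. Rows, phases and times depend only on the site.

An attribute $\alpha=(x_j\bmod q)$ has \textit{direction} $j$ and \textit{step} $v=(n/q)e_j$. Adding $v$ changes this residue and no other. Let $C_\alpha=\{0,v,\dots,(q-1)v\}$. For a set $J$ of attributes and $A\subseteq\Z^3$, put
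\[C_J=\sum_{\alpha\in J}C_\alpha,\qquad C^J=\sum_{\alpha\notin J}C_\alpha,\qquad A^J=1_A*1_{C^J}.\]
We use the last notation for functions as well as sets. The \textit{window} of $A$ at $x$ is $W(x)=A\cap(x-C^\emptyset)$. The set $x-C^\emptyset$ lies over the site of $x$ and has exactly one point for each choice of attributes. So for $c\in C_J$,
\begin{equation}\label{eq_window}
A^J(x-c)=\#\{a\in W(x): a\text{ and }x-c\text{ have the same $J$-attributes}\}.
\end{equation}
In other words, $A^J$ forgets the attributes outside $J$.

\subsection*{The background}
At each site place copies of $X$ and $X'$ with $\kappa$ points in total, in a way that depends only on the rows. When the row of a partition $\pi$ varies and the other rows are fixed, we see $q_\pi$ points. Number them by $\Z/q_\pi$, independently of the rest of the site. We now give attributes to all points.

\textit{Colors.} A single of $\pi$ takes its own number as its color. For each block $\sigma$, fix a bijection between its phases and its points. All points in a copy of $\sigma$ take the number of the point of that copy which corresponds to the current phase.

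\textit{Hands.} Fix a clock $\ell$ of $\Omega_j$, and put $L=|Y_0|$. Choose disjoint sets $Z_\gamma$ of size $L$, for $\gamma\in\Z/\ell$. The set $Z_\gamma$ consists of $U(E)$, where $E$ is the clock class of reading $\gamma$ if there is one, and of points of $D_j$. The hand equals $\gamma$ on $Z_\gamma$. At all other points it equals the time.

\textit{Labels.} The label of $\sigma$ is zero outside $\sigma$. On $\sigma$ it is a fixed bijection that agrees with $\iota$ on $\sigma\cap T$. The index block of a clock is the only exception. For it, fix a set $\Theta$ of size $L$ with $\iota(T)\subseteq\Theta\subseteq\{0,\dots,L-1\}^3$, and bijections $\iota_\gamma\colon Z_\gamma\to\Theta$ that agree with $\iota$ on $Z_\gamma\cap T$. At time $\varphi$, a point $u\in Z_\gamma$ has the label
\begin{equation}\label{eq_label}
\iota_\gamma(u)+L\bigl(1+[\gamma-\varphi]\bigr)e_j ,
\end{equation}
where $[\cdot]\in\{0,\dots,\ell-1\}$ is the residue modulo $\ell$. The other points of the block receive the remaining labels in a fixed way, agreeing with $\iota$ on $T$.

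The \textit{background} $\Lambda$ is the multiset of all lifts of these points to $\Z^3$. By the choice of directions and of $\iota$, \textit{the points of arm $j$ differ only in attributes of direction $j$}. So the line parallel to $e_j$ through a lift of a hub contains lifts of the whole arm $j$ of that molecule. The hands of the hub modulo the $p_i$ equal their times, so the hub satisfies $x_1\equiv x_2\equiv x_3\pmod P$.

\subsection*{The model}
Suppose there is a framed tiling of size $k\times k$, and let $w_j$ be the exact solutions of Lemma \ref{lem_puzzle}(a). On each line just described, let $u=w_j(x_{j+1},x_{j+2})$, and make the following exchanges in arm $j$.
\begin{itemize}
\item In the marker partition of arm $j$, exchange the colors and labels of $u$ and $o_j$.
\item In the index partition of each clock of $\Omega_j$, exchange the labels of $u$ and $o_j$.
\item In the index partition of each letter class $E$ of $\Omega_j$, exchange the label of $u$ with that of a fixed point of $E$ if $u\in E$, and with that of $o_j$ otherwise.
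\end{itemize}
These exchanges move some classes modulo $ne_j$ along the line. Let $\delta_j$ be the resulting change of multiplicities, summed over all such lines. The \textit{model} is $\Lambda+\delta_1+\delta_2+\delta_3$. It is periodic if $k<\infty$.

The model is nonnegative because no point is moved twice. Indeed, only the hub lies in more than one arm. It is moved in direction $j$ only if $u=*$. In that case $s_{p_{j+1}}(x_{j+1})$ has sign $+$ and $s_{p_{j+2}}(x_{j+2})$ has sign $-$, and this cannot hold for two values of $j$.

\subsection*{Guards and relations}
Let $J_\pi$ consist of the color of $\pi$ and the labels of its blocks. In $(\Z/M)^3$, let $R_\pi$, $V_\sigma$ and $S_\sigma$ be the subgroups in which only the row of $\pi$, the label of $\sigma$, and the phase of $\sigma$ vary, respectively. We apply the notation of Lemma \ref{lem_trans} to the blocks of $\pi$.

Let $\Phi$ be a common transversal of the $H_\sigma$, and also of $H_0$ if $\pi$ is not static. Let $\Psi\subset\Z^3$ be any set of representatives of $R_\pi+\Phi$. The set $\Psi+C^{J_\pi}$ is called a \textit{guard} of $\pi$.

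Write $\partial_vf(x)=f(x)-f(x-v)$. Let $N_j$ consist of the colors $t_X$, $t_Y$ and $t_{D_i}$ for $i\ne j$; they single out $Y_j$. We impose five groups of relations on an unknown set $A$.

\begin{enumerate}
\item[(R1)] For $J$ the union of all $J_\pi$ with $\pi$ static, $A^J$ is invariant under $M\Z^3$ and under the steps of $t_1,t_2,t_3$. For the marker partition $\pi$ of arm $j$, $A^{J_\pi\cup N_j}$ is invariant under $M\Z^3$.

\item[(R2)] For each static or marker partition $\pi$ and each block $\sigma$ of $\pi$, we have $\partial_\xi\partial_dA^{J_\pi}=0$ for all $\xi\in S_\sigma\setminus\{0\}$ and $d\in H_\sigma\setminus H_0$.

\item[(R3)] For the following blocks $\sigma$ of partitions $\pi$, and attributes $\alpha$, we have $\partial_\xi\partial_{v+h}A^{J_\pi\cup\{\alpha\}}=0$:
\begin{enumerate}
\item[(a)] $\sigma$ is a block of a static partition, and $\alpha=t_X$;
\item[(b)] $\sigma$ is an atom, and $\alpha$ is a static color;
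\item[(c)] $\sigma$ is the marker block of arm $j$, and $\alpha\in N_j$;
\item[(d)] $\sigma=U(E)$ for a clock class $E$, and $\alpha$ is the hand of that clock;
\item[(e)] $\sigma$ is an atom inside $Y_j$ that contains no word of $\Omega_j$, and $\alpha=t_j$.
\end{enumerate}
Here $v$ runs over the three steps of the label of $\sigma$. The vector $h$ runs over $0$ and a basis of $\{h\in M\Z^3:\alpha(h)=0\}$. Finally $\xi=(n/a)e_i$, where $i$ is the direction of $\alpha$ and $x_i\bmod a$ is a component of the phase of $\sigma$.

\item[(R4)] Choose $m_j>0$ with $m_j\equiv1\pmod{Pr_j}$ and $m_j\equiv0\pmod{Mr_{j+1}r_{j+2}}$. For $(z,z')\in\Pi$ put
\[g_j(z,z')=m_j(ze_j+ze_{j+1}+z'e_{j+2}).\]
Let $E$ be a class of a letter of $\Omega_j$ with vector $h$, and let $\pi$ be its index partition. Then $A^{J_\pi\cup\{t_j,t_{U(E)}\}}$ is invariant under $g_j(h)$.

\item[(R5)] For a clock of $\Omega_j$ with hand $y$, time $\varphi$ and index partition $\pi$, the function $A^{J_\pi\cup\{t_j,y\}}$ is invariant under $\{g\in M\Z^3:y(g)=\varphi(g)\}$.
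\end{enumerate}

\begin{lemma}\label{lem_model}
The model is a set. It is a co-tile of every guard, and it satisfies \textup{(R1)--(R5)}.
\end{lemma}

\begin{proof}
The number $\Lambda^J(x)$ counts the points placed at the site of $x$ that have the $J$-attributes of $x$. The function $\delta_j$ is $ne_j$-periodic. Its convolution with those $C_\alpha$, $\alpha\notin J$, that have direction $j$ therefore records, line by line, the change in the multiset of $J$-attributes on the arm. In particular, $\delta_j^J=0$ if this multiset never changes.

This applies to $J=J_\pi$, and to all the sets $J$ in the relations except in (R3e) and (R4). For (R5), note that $u$ and $o_j$ have the same hand because $w_j$ is exact. In (R3e) and (R4), it applies to the two directions other than $j$.

\textit{Guards and \textup{(R2)}.} On a coset of $R_\pi+G$ the color of $\pi$ is fixed, and it is the number of exactly one point. If this point lies in a block $\sigma$, the color occurs in one row and at one phase of $\sigma$. It occurs there with every label of $\sigma$, and at all phases of the other blocks. So $\Lambda^{J_\pi}$ restricts to the indicator of a coset of $H_\sigma$. If the point is a single, we get a coset of $H_0$. Hence the convolution of the model with every guard is $1$, and in particular the model is a set. Each of these cosets is invariant under $d$ or under $\xi$, which gives (R2).

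\textit{Relation \textup{(R1)}.} This holds because the attributes involved do not depend on the times.

\textit{Relation \textup{(R3)}.} Work with $\Lambda$, or with $\Lambda+\delta_j$ in case (e), and separate the points in copies of $\sigma$ from the others. On each copy of $\sigma$, the attribute $\alpha$ is constant and independent of the times. So the contribution of these points is invariant under $v+h$. The attributes of the other points do not depend on the phase of $\sigma$, so their contribution is invariant under $\xi$. In case (e) this uses that $\xi$ is parallel to $e_j$, and therefore does not change $u$.

\textit{Relation \textup{(R4)}.} Here $\Lambda^J$ is invariant under $M\Z^3$. On a line with $u\notin E$ the multiset of $J$-attributes is unchanged. On a line with $u\in E$, the color of the single passes from the index label of $o_j$ to that of the fixed point of $E$, whatever $u$ is.

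The vector $g_j(h)$ is divisible by $Mr_{j+1}r_{j+2}$, and its coordinates are congruent modulo $P$. Among the attributes of the hub in directions other than $j$, only two kinds depend on the times. These are the hands modulo the $p_i$, which equal their times, and the labels \eqref{eq_label} for the clocks $r_{j+1}$ and $r_{j+2}$. So $g_j(h)$ maps the lines of arm $j$ of a molecule to those of the same molecule at the translated site. It preserves the condition $u\in E$, since the letter is invariant under $m_jh$. Thus $\delta_j^J$ is invariant too.

\textit{Relation \textup{(R5)}.} When the time increases by $1$, the hand that accompanies each index label increases by $1$. For points of the $Z_\gamma$ this follows from \eqref{eq_label}, and for the others it is clear. The accompanying colors do not change, because all the $Z_\gamma$ lie in the marker block and in the index block.
\end{proof}

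\subsection*{The tiles}
The relations amount to finitely many equations $\partial_gA^J=0$ and $\partial_\xi\partial_dA^J=0$, each with $J\supseteq J_\pi$ for some $\pi$. For each equation, Lemma \ref{lem_trans}(a) gives a guard $F$ of $\pi$ with $0\in\Psi$, and in the second case also $\xi+d\in\Psi$. Since $C^J\subseteq C^{J_\pi}$, the function
\[F'=1_F-\partial_g1_{C^J}\qquad\text{or}\qquad F'=1_F-\partial_\xi\partial_d1_{C^J}\]
is nonnegative. A co-tile $A$ of $F$ satisfies the equation exactly when $1_A*F'=1$.

Let $\mathcal F$ consist of all these $F$ and $F'$, together with one guard from Lemma \ref{lem_trans}(b) for each static partition. This family is computable from $\mathcal M$, without knowing whether a model exists. If some $F'$ takes a value greater than $1$, then by Lemma \ref{lem_model} there is no model, so $\mathcal M$ rejects. In that case we replace $\mathcal F$ by $\{\{0\},\{0,e_1\}\}$, which has no common co-tile, and the theorem holds. From now on all members of $\mathcal F$ are sets.

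\section{Rigid Molecules with Movable Markers}\label{sec_proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
Let $Q$ be the polycube obtained from $\mathcal F$ by Lemma \ref{lem_merge}. If $\mathcal M$ accepts or runs forever, the model gives a tiling, and this tiling is periodic if $\mathcal M$ accepts. Now let $A$ be any common co-tile of $\mathcal F$, so that (R1)--(R5) hold. We show that $\mathcal M$ does not reject, and that $A$ is not weakly periodic if $\mathcal M$ runs forever.

\begin{itemize}

\item \textbf{Every color class is a block or a single.} Let $\pi$ be a static or marker partition. By (R1), $A^{J_\pi}$ is a function on $(\Z/M)^3$. Let $b$ be its restriction to a coset of $R_\pi+G$. Any guard of $\pi$ in $\mathcal F$ shows that $b$ is the indicator of a set of size $|H_0|=|H_\sigma|$.

By (R2), $\partial_\xi b$ is $H_\sigma$-invariant for each $\xi\in S_\sigma$. If one of these functions is nonzero, it takes the value $1$, because its sum is zero. Then $b=1$ on a whole coset of $H_\sigma$, and so $b$ is the indicator of that coset. Otherwise $b$ is the indicator of a coset of $H_0$. For static $\pi$, the guard from Lemma \ref{lem_trans}(b) excludes this last case.

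By \eqref{eq_window}, a nonempty color class in a window therefore either has $|\sigma|$ points, one for each label of $\sigma$, or has one point. We call it a block of type $\sigma$ or a single, respectively. Static partitions have no singles.

\item \textbf{The tested attributes are constant on blocks.} Take $\sigma$ and $\alpha$ as in (R3), and put $J=J_\pi\cup\{\alpha\}$. Let $x$ lie in one of the cosets of $H_\sigma$ just found. Then $A^{J_\pi}$ vanishes at $x-\xi$ and at $x-\xi-v-h$, and so does $A^J\le A^{J_\pi}$. Hence (R3) reads $A^J(x)=A^J(x-v-h)$.

Taking $h=0$ shows that $\alpha$ is constant on every block of type $\sigma$ in every window. The other vectors $h$ show that this constant does not change when the window is translated by $M\Z^3$.

\item \textbf{A real molecule must occur.} Let $\pi$ be a marker partition with block $\sigma$. By the first step, the sum of $|W(x)|$ over a coset of $R_\pi+S_\sigma$ is $q_\pi|\sigma|$. This is not divisible by $K'$. So for the partition $\{X,X'\}$, some window $W(x^0)$ contains a block of type $X$. By (R1), every window $W(x)$ with $x\in x^0+M\Z^3$ contains a copy of this block with the same static attributes. From now on we consider only these windows and these copies.

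\item \textbf{The molecule is rigid.} Let $U\in\mathcal U$. By (R3a), the molecule is a union of blocks of the partition defined by $U$. Since $K'>K$, and since $|U|$ and $K-|U|$ are coprime and greater than $1$, it contains exactly one block of type $U$ and one of type $X\setminus U$. In particular, it contains one copy of every atom.

If two atoms met, each would contain the other by (R3b), although their sizes differ. So the atoms are disjoint. They leave exactly one point uncovered, which we call the hub. By (R3b) again, the block of type $U$ is a union of atoms, possibly with the hub. By Lemma \ref{lem_sizes}, its size forces it to be the intended union.

\item \textbf{Each direction has a marker.} By (R3c), the set $Y_j$ is a union of classes of the color $t_j$. These classes have size $1$ or $|Y_j|-1$, so one of them is a single. Fix its color in $W(x^0)$. By (R1), each of our windows has exactly one point of this color, and that point lies in $Y_j$. We call it \textit{marker} $j$.

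By (R3e), the marker is the hub or lies in an atom $B_u$ with $u\in\Omega_j$. Its position thus defines a word $\omega_j(x)\in\Omega_j$ for each $x\in x^0+M\Z^3$.

\item \textbf{The markers solve the puzzles.} By (R4) and \eqref{eq_window}, marker $j$ has the same color $t_{U(E)}$ in $W(x)$ and in $W(x+g_j(h))$. So the letter of $\omega_j$ with vector $h$ is invariant under $g_j(h)$.

By (R5), for each clock of $\Omega_j$ the hand of marker $j$ in $W(x)$ is $\varphi(x)$ plus a constant. By (R3d), this hand is determined by the reading of $\omega_j(x)$ whenever that reading is defined. So the reading determines the time, throughout $x^0+M\Z^3$.

Hence $(z,z')\mapsto\omega_j(x+g_j(z,z'))$ is a solution for each $x\in x^0+M\Z^3$. By Lemmas \ref{lem_puzzle}(b) and \ref{lem_frame}, $\mathcal M$ does not reject. For the remaining steps, assume that $\mathcal M$ runs forever.

\item \textbf{Within a plane, the hub slides in at most one direction.} Let $\tau_j(x)$ be the color $t_j$ of the hub in $W(x)$. It determines whether $\omega_j(x)=*$. Let $\pi=\{X,X'\}$, and let $v_j$ be the step of $t_j$. Choose $c\in C_{J_\pi}$ so that $x-c$ has the $J_\pi$-attributes of the hub.

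By (R1), $A^{J_\pi}=1$ on the grid $x-c+\sum_j\Z v_j$, which contains $x-c+n\Z^3$. On this grid, $A^{J_\pi\cup\{t_1,t_2,t_3\}}$ therefore marks the corners of a tiling by translates of the box $C_{t_1}+C_{t_2}+C_{t_3}$. For $x'\in x+n\Z^3$, the corner of the box containing $x'-c$ has the colors $\tau_j(x')$. So these colors are the offsets of that box modulo its side lengths.

The boxes meeting a line parallel to $e_j$ are stacked end to end. Hence
\begin{equation}\label{eq_stack}
\tau_j(x+ne_j)=\tau_j(x).
\end{equation}
Now look at a plane of the grid parallel to $e_i$ and $e_j$. Suppose two adjacent lines parallel to $e_j$ have different $j$-offsets. Then no box meets both lines, so all boxes meeting the plane have the same $i$-offset. Consequently,
\begin{equation}\label{eq_plane}
\tau_i\text{ or }\tau_j\text{ is constant on }x+n(\Z e_i+\Z e_j)\qquad(i\ne j).
\end{equation}

\item \textbf{The three puzzles share their signs.} The reading of $\omega_j$ for the clock $r_j$ is a bijective function of the time. The $r_j$ are distinct primes, so we can choose $x^1\in x^0+M\Z^3$ at which all three of these readings equal $1$. Put $m=m_1m_2m_3$. Then $m\equiv1\pmod P$, $Mr_1r_2r_3\mid m$ and $n\mid mP$.

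Let $z\in\Z^3$ satisfy $z_1\equiv z_2\equiv z_3\pmod P$. The vector $mz$ differs from $(m/m_j)\,g_j(z_{j+1},z_{j+2})$ by a multiple of $ne_j$. By \eqref{eq_stack} and Lemma \ref{lem_puzzle}(b),
\begin{equation}\label{eq_hub}
\omega_j(x^1+mz)=*\iff \chi_j(z_{j+1})=+\ \text{ and }\ \chi'_j(z_{j+2})=- ,
\end{equation}
where $\chi_j$ is a $p_{j+1}$-adic sign sequence and $\chi_j'$ is a $p_{j+2}$-adic sign sequence.

The two sequences that read the coordinate $z_i$ are $\chi_{i+2}$ and $\chi'_{i+1}$. Away from their centers they extend to locally constant functions on $\Z_{p_i}$, and each takes the value $+$ on a set of measure $1/2$. Suppose that $\chi_{i+2}=+$ and $\chi'_{i+1}=-$ on some ball. Choose an integer $a$ in this ball that is congruent to the center of $\chi'_{i+2}$ modulo $p_{i+1}$, and to the center of $\chi_{i+1}$ modulo $p_{i+2}$. Let $z$ run over $(a,a,a)+P(\Z e_{i+1}+\Z e_{i+2})$. By \eqref{eq_hub}, both $\tau_{i+1}$ and $\tau_{i+2}$ vary, which contradicts \eqref{eq_plane}.

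So there is no such ball. Since the measures are equal, there is no ball with the opposite signs either. The two sequences therefore agree away from their centers. As the center is the only point of discontinuity, the centers agree too. Call the common sequence $\psi_i$ and its center $\theta_i$.

\item \textbf{The tiling is not weakly periodic.} Suppose that it is. After passing to multiples of the periods, there is a finite set $\mathcal V\subset P\Z^3\setminus\{0\}$ such that every point of $A$ lies on a full progression in $A$ with difference $mv$, for some $v\in\mathcal V$.

Choose an integer $a$, different from the $\theta_i$, such that $\psi_i(a)=+$ for all $i$. By the Chinese remainder theorem we can also require, for each $i$, that $a-\theta_i$ has greater $p_i$-adic valuation than every nonzero coordinate of every vector in $\mathcal V$. Put $z=(a,a,a)$. By \eqref{eq_hub}, the hub of $W(x^1+mz)$ is not a marker.

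Let $mv$ be the difference of a progression in $A$ through this hub. Since $mv\in n\Z^3$, all its terms have the same attributes. They are the hubs of the windows $W(x^1+m(z+kv))$ for $k\in\Z$. So none of these hubs is a marker.

Choose $i$ such that the $i$-th coordinate of $v$ is nonzero. For $k$ prime to $p_i$, the value of $\psi_i$ at the $i$-th coordinate of $z+kv$ is a fixed sign times the Legendre symbol of $k$. Choose $k$ modulo $p_i$ so that this value is $-$. Make $k$ divisible by high powers of $p_{i+1}$ and $p_{i+2}$, so that the other two signs remain $+$. Then \eqref{eq_hub} with $j=i+1$ says that the hub is a marker. This is a contradiction.
\end{itemize}

By Lemma \ref{lem_merge}, every tiling of $\R^3$ by $Q$ is a translate of a dilate of such a set $A$. This proves all three assertions.
\end{proof}

\section{Conclusion}\label{sec_remark}

By \cite{b20}, every translational tile of $\Z^2$ tiles periodically, and tilability is decidable there. So neither corollary of Theorem \ref{thm_main} has an analogue for polyominoes. Appending zero coordinates to $Q$ shows that periodic tiling with one connected tile is undecidable in $\Z^d$ for every $d\ge3$. This extension does not preserve strong aperiodicity, which suggests the following problem.

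\begin{problem}[Strong Aperiodicity in Higher Dimensions]
For every $d\ge4$, is there a translational tile of $\Z^d$ with no weakly periodic tiling?
\end{problem}

The polycube $Q$ is connected, but its corridors create many handles. Can a strongly aperiodic translational monotile be homeomorphic to a ball?

\begin{thebibliography}{99}

\bibitem{b66} R. Berger, \textit{The undecidability of the domino problem}, Mem. Amer. Math. Soc. 66 (1966).

\bibitem{b20} S. Bhattacharya, \textit{Periodicity and decidability of tilings of $\Z^2$}, Amer. J. Math. 142 (2020), 255--266.

\bibitem{bu62} J. R. B\"uchi, \textit{Turing-machines and the Entscheidungsproblem}, Math. Ann. 148 (1962), 201--213.

\bibitem{dl26} E. D. Demaine and S. Langerman, \textit{Tiling 3D space by (translates of) a single polycube is undecidable}, arXiv:2610.12392.

\bibitem{gk23} R. Greenfeld and M. N. Kolountzakis, \textit{Tiling, spectrality and aperiodicity of connected sets}, arXiv:2305.14028.

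\bibitem{gt21} R. Greenfeld and T. Tao, \textit{The structure of translational tilings in $\Z^d$}, Discrete Anal. (2021), Paper No. 16.

\bibitem{gt24} R. Greenfeld and T. Tao, \textit{A counterexample to the periodic tiling conjecture}, Ann. of Math. 200 (2024), 301--363.

\bibitem{gt25} R. Greenfeld and T. Tao, \textit{Undecidability of translational monotilings}, J. Eur. Math. Soc. (2025), doi:10.4171/JEMS/1673.

\bibitem{gk72} Yu. Gurevich and I. Koryakov, \textit{Remarks on Berger's paper on the domino problem}, Siberian Math. J. 13 (1972), 319--321.

\bibitem{ks71} G. Katona and D. Sz\'asz, \textit{Matching problems}, J. Combin. Theory Ser. B 10 (1971), 60--92.

\bibitem{k25a} Y. Kim, \textit{Undecidability of tiling the plane with a set of 5 polyominoes}, preprint, 2025.

\bibitem{k25b} Y. Kim, \textit{Undecidability of translational tiling with 2 polycubes}, arXiv:2508.11725.

\bibitem{mss22} T. Meyerovitch, S. Sanadhya and Y. Solomon, \textit{A note on reduction of tiling problems}, arXiv:2211.07140.

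\bibitem{mit25} MIT--ULB CompGeom Group, \textit{Undecidability of tiling with a tromino}, arXiv:2509.07906.

\bibitem{o09} N. Ollinger, \textit{Tiling the plane with a fixed number of polyominoes}, LATA 2009, Lecture Notes in Comput. Sci. 5457, 638--647.

\bibitem{oai26} OpenAI, \textit{A translational tile with no fully periodic tiling in dimension three}, preprint, 2026, github.com/openai/math.

\bibitem{t26} I. Tsiokos, \textit{A strongly aperiodic monotile in three dimensions}, arXiv:2609.19214.

\bibitem{wang61} H. Wang, \textit{Proving theorems by pattern recognition II}, Bell System Tech. J. 40 (1961), 1--41.

\bibitem{yz25} C. Yang and Z. Zhang, \textit{Undecidability of translational tiling of the plane with four tiles}, arXiv:2506.19295.

\end{thebibliography}

\end{document}
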